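\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\FJ}{\operatorname{FJ}}
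\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\HK}{{\mathrm{HK}}}
\newcommand{\st}{{\mathrm{st}}}
\newcommand{\pst}{{\mathrm{pst}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\pr}{{\mathrm{pr}}}
\newcommand{\by}{\xrightarrow}
\newcommand{\iso}{\by{\sim}}
\newcommand{\inj}{\hookrightarrow}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Corr}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem*{Qn}{Question}

\begin{document}
\title{Fourier--Jacobi cycles and Lubin--Tate spaces}
\author{Claude}
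\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier--Jacobi cycles of the arithmetic Gan--Gross--Prasad conjecture for $U(n)\times U(n)$ are nontrivial in every rank $n\ge 2$, over every totally real field other than $\Q$. Given a generic holomorphic representation $\pi_1$ and a Weil representation, we find infinitely many $\pi_2$ for which the cycle has a nonzero $p$-adic Abel--Jacobi class. Up to an unramified twist, the component of $\pi_2$ at a place above $p$ may be any supercuspidal representation with unramified central character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cycles on products of Shimura varieties}
Two families of homologically trivial cycles on unitary Shimura varieties are expected to play, for Rankin--Selberg $L$-functions, the part that Heegner points play in the Gross--Zagier formula:

\begin{description}
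\item[Gan--Gross--Prasad] the graph of the embedding of a special divisor, for $\GL_n\times \GL_{n+1}$ \cite[\S 27]{ggp}.
\item[Liu] the Fourier--Jacobi cycle, which is the image of a Shimura variety $X$ in $X\times X\times A$ for a CM quotient $A$ of its Albanese variety, for $\GL_n\times\GL_n$ \cite{liu}.
\end{description}

In both cases, the conjecture is that an isotypic component of the cycle is nonzero exactly when some local conditions hold and the central derivative of the $L$-function is nonzero. The corresponding statement for Fourier--Jacobi \emph{periods} and central \emph{values} is now a theorem of Boisseau, Lu and Xue \cite{blx}.

A more basic problem is whether these cycles are ever nonzero. For periods this is easy, because a product of automorphic forms has a spectral expansion. For cycles there is no such argument, and the results I know of concern small rank:

\begin{itemize}
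\item Heegner points of large conductor have infinite order (Cornut \cite{cornut}, Vatsal \cite{vatsal}).
\item For $n=2$, the Fourier--Jacobi cycle is a component of the modified diagonal of a Shimura curve. Nonvanishing theorems for the modified diagonal of modular curves are due to Kerr--Li--Qiu--Yang \cite{klqy} and Lupoian--Rawson \cite{lr}; Shnidman and Sweeting \cite{ss} give a local criterion for curves with semistable reduction.
\item Xue \cite{xue} treats endoscopic cases of the first conjecture for $U(2)\times U(3)$.
\end{itemize}

As far as I am aware, no Fourier--Jacobi cycle attached to cuspidal representations of $\GL_n\times \GL_n$ has been shown to be nonzero for any $n\ge 3$. The purpose of this paper is to solve this nonvanishing problem for all $n$. Two of the three representations involved are given in advance, and the cycle is detected by its \'etale Abel--Jacobi class.

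\subsection{Main results}\label{s1.2}
Let $F\ne \Q$ be a totally real field and $E\subset \C$ a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $n=d+1\ge 2$, of signature $(d,1)$ at the given infinite place and $(n,0)$ at the others. Put $G=\Res_{F/\Q}U(V)$. For a neat compact open subgroup $K\subset G(\A_f)$, the Shimura variety $X_K$ is smooth and projective of dimension $d$ over $E$; we write $X_\infty$ for the tower.

Let $\mu$ be a conjugate symplectic Hecke character of $E$ of weight one. Liu attaches to it an abelian variety $A_\mu/E$ with complex multiplication by a field $M_\mu\subset \C$, and shows that
\[\varinjlim_K\Hom_E(\Alb_{X_K},A_\mu)_\Q\otimes_{M_\mu}\C\]
is a direct sum of irreducible Weil representations $\omega(\mu,\epsilon,\chi)$ of $G(\A_f)$ \cite[Th. 1.1]{liu}. We fix one of these summands and call it $\theta$. Let $\ell_\mu\subset H^1(A_\mu)$ be the line on which $M_\mu$ acts through its inclusion in $\C$, and let $t_\mu$ be the Chow projector onto the corresponding summand of $h^1(A_\mu)$. We assume that $\ell_\mu$ is spanned by a holomorphic form $\alpha_\mu$. This is no restriction: the $E$-schemes $X_K$ have a description as above for every embedding of $E$ into $\C$, and one embedding in each conjugate pair has this property.

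Say that a Hecke operator of level $K$ is \emph{attached to} an irreducible representation $\pi$ of $G(\A_f)$ if it kills all the isotypic components of $H^*(X_K)$ other than that of $\pi$. For $\phi\in \theta^K$ and operators $t_1,t_2$ attached to $\pi_1,\pi_2$, the \emph{Fourier--Jacobi cycle} is
\begin{equation}\label{eqFJ}
\FJ(t_1,t_2;\phi)=t_2\circ \Delta^*\circ \bigl(t_1\times (\phi^*\circ t_\mu)\bigr),
\end{equation}
where $\Delta:X_K\to X_K\times X_K$ is the diagonal. It is a cycle on $X_K\times A_\mu\times X_K$, written as a correspondence from $X_K\times A_\mu$ to $X_K$.\footnote{A homomorphism $\Alb_{X_K}\to A_\mu$ is viewed, up to a multiple, as the morphism $X_K\to A_\mu$ which kills the $0$-cycle $c_1(\Omega^d)^d$ on each geometric component. Up to a constant and to the choice between $\pi_i$ and its contragredient, \eqref{eqFJ} is the cycle of \cite[\S 1.1]{liu}.}

Let $p$ be an odd prime which splits completely in $E$. We fix an isomorphism $\C\simeq \bar\Q_p$. It determines a place $v$ of $E$, hence a factor $G_v\simeq \GL_n(\Q_p)$ of $G(\Q_p)$.

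\begin{Thm}\label{T1}
Let $\pi_1$ be an irreducible subrepresentation of $H^0(X_{\infty,\C},\Omega^d)$. Suppose that $\pi_1$ and $\theta$ are unramified at $p$, and that $\pi_{1,v}$ is generic. Let $\sigma$ be an irreducible supercuspidal representation of $G_v$ with unramified central character. Then there exist
\begin{itemize}
\item an irreducible representation $\pi_2$ occurring in $H^d(X_\infty)$, such that $\pi_{2,v}$ is an unramified twist of $\sigma$;
\item a level $K$, operators $t_1,t_2$ attached to $\pi_1,\pi_2$, and $\phi\in\theta^K$,
\end{itemize}
such that $\FJ(t_1,t_2;\phi)$ is homologically trivial and has a nonzero $p$-adic \'etale Abel--Jacobi class. This class remains nonzero on the inertia group at $v$.
\end{Thm}

By Matsushima's formula, $H^d_{\text{\'et}}(X_{\infty,\bar E},\bar\Q_p)=\bigoplus_\pi \pi\otimes R(\pi)$ for certain Galois representations $R(\pi)$. The class in Theorem \ref{T1} has a nonzero component in $H^1(E,R)$, where
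\begin{equation}\label{eqR}
R=\Hom(R(\pi_1)\otimes \ell_\mu,R(\pi_2)).
\end{equation}

\begin{Corr}\label{C1}
For $\pi_1$, $\theta$ and $p$ as in Theorem \ref{T1}, there are infinitely many $\pi_2$, no two of which are twists of each other, such that $H^1(E,R)$ contains a nonzero class coming from a Fourier--Jacobi cycle.
\end{Corr}

These two statements are unconditional, and their proofs use no trace formula. Liu's conjecture is phrased in terms of representations of $\GL_n(\A_E)$. To pass to this language we need the standard description of the cohomology of $X_\infty$, which comes from the endoscopic classification and the Langlands--Kottwitz method. Since it depends on work which is not all published, we state it as a hypothesis; see \cite[\S 3.2]{ltxzz} for its status when $F\neq \Q$.

\begin{hyp}\label{h1}
Every $\pi$ occurring in $H^*(X_\infty)$ has an automorphic base change $\Pi$ to $\GL_n(\A_E)$, which agrees with $\pi$ at the split places. If $\Pi$ is cuspidal, then it is relevant in the sense of \cite[Def. 1.2]{liu}, $\pi$ occurs only in degree $d$, and the semisimplification of $R(\pi)$ is the $n$-dimensional Galois representation attached to $\Pi$, suitably normalised.
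\end{hyp}

\begin{Corr}\label{C2}
Assume Hypothesis \ref{h1}. Let $\pi_1$ occur in $H^*(X_\infty)$ and have a cuspidal base change, and let $\theta=\omega(\mu,\epsilon,\chi)$ be as above. Then there are infinitely many $\pi_2$ with cuspidal base change such that:\\
a) Liu's functional $\FJ_\epsilon$ is nonzero, that is, assertion (a) of \cite[Conj. 1.4]{liu} holds.\\
b) The Bloch--Kato Selmer group $H^1_f(E,R)$ contains a nonzero cycle class, for a suitable $p$.\\
c) If $n\ge 3$, the cycle is not algebraically equivalent to $0$ over $\bar E$.
\end{Corr}

We prove nothing about the $L$-function; the conjecture predicts that it has a simple central zero in each of these cases. Nor does the method decide the case of a given triple. In particular it leaves open:

\begin{Qn} For fixed $\pi_1$ and $\pi_2$, is there always a $\mu$ for which the Fourier--Jacobi cycle is nonzero?
\end{Qn}

\subsection{Comments on the proofs}
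The cup product of a $d$-form $\omega$ and a $1$-form $\alpha$ on a variety of dimension $d$ is zero for trivial reasons. The Abel--Jacobi class of \eqref{eqFJ} measures what is left of it: one expects its $p$-adic logarithm to be the de Rham class of $(\int \alpha)\,\omega$. In good reduction and for modular curves, formulas of this shape are due to Bertolini--Darmon--Prasanna \cite{bdp} and Darmon--Rotger \cite{dr}, where $\int\alpha$ is a Coleman primitive on the ordinary locus.

We work on the supersingular locus instead. The supercuspidal part of de Rham cohomology lives in finitely many copies of a Lubin--Tate space, and there $\int\alpha$ is the pull-back of a power series. This localisation is Boyer's argument \cite{boyer,ht}, transposed from $l$-adic to de Rham cohomology; for the de Rham cohomology of the tower itself, see \cite{cdn} when $n=2$ and \cite{junger} for the first covering. The link with the \'etale class goes through the comparison theorem of Colmez and Nizio\l\ \cite{cn1,cn2}.

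I do not know how to decide whether one given form $(\int\alpha)\,\omega$ is exact. The main point is that it moves in a family. Near a supersingular point, suitable prime-to-$p$ Hecke translations act on $\alpha$ through a dense subgroup of the units of a division algebra. The local classes of the translated cycles are therefore values of one locally analytic function on a $p$-adic Lie group. By the work of Gross and Hopkins \cite{gh}, the derivative of this function is the class of the \emph{global holomorphic} form $\omega\otimes\alpha$, with coefficients in a local system, and Hodge theory shows that this class is nonzero. Thus the Hecke orbit behaves like the base of a normal function, whose infinitesimal invariant in the sense of Griffiths \cite{griff} is $\omega\otimes \alpha$.

It remains to give $\omega\otimes\alpha$ a supercuspidal component. This is done by the method of Burger--Sarnak \cite{bs} and Harris--Li \cite{hl}.

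\subsection{Contents of this paper}
\S \ref{s2} gives a local condition for the graph of a morphism to have a nonzero Abel--Jacobi class (Proposition \ref{p2.3}); Shimura varieties play no part in it. In \S \ref{s3} we choose the forms $\omega$ and $\alpha$. \S \ref{s4} checks the hypotheses of \S \ref{s2} for the Shimura variety (Theorem \ref{t4.1} and Proposition \ref{p4.3}). The derivative is computed in \S \ref{s5}, and the pieces are assembled in \S \ref{s6}.

\subsection{Notation}
We put $\Lambda=\bar\Q_p$ and identify it with $\C$. For a variety $Y$ over a field $k$, $H^i(Y)$ is the \'etale cohomology of $Y_{\bar k}$ with coefficients in $\Lambda$. Let $L$ be the completion of the maximal unramified extension of $E_v=\Q_p$. Its absolute Galois group $I$ is the inertia group at $v$. For a representation $M$ of $I$ we write $D_\st(M)=(M\otimes_{\Q_p}B_\st)^I$, and likewise $D_\dR(M)$.

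Over $L$, functions, differential forms, de Rham and Hyodo--Kato cohomology are tacitly tensored with $\Lambda$ over $\Q_p$. In this way a holomorphic form on $X_{K,\C}$ gives a form on $X_{K,L}$. Every argument takes place over a finite extension of $\Q_p$ inside $\Lambda$, so this raises no topological question.

If $g\in G(\A_f)$ and $K'\subseteq gKg^{-1}$, right translation by $g$ defines a finite \'etale morphism $X_{K'}\to X_K$, which we call a \emph{Hecke map}. We fix a hyperspecial subgroup $K_p\subset G(\Q_p)$. Its factor at $v$ is $K_v=\GL_n(\Z_p)$, and $K_v(m)$ is the kernel of reduction modulo $p^m$.

\section{The Abel--Jacobi class of a graph}\label{s2}

\subsection{Correspondences and extensions}\label{s2.1}
Let $Y,Z$ be smooth projective varieties over $k=E$ or $L$, with $Y$ of pure dimension $d\ge 1$. Let $c\in CH^{\dim Z}(Z\times Y)\otimes\Lambda$ be a correspondence from $Z$ to $Y$. Its class in continuous \'etale cohomology is a morphism $R\Gamma(Z_{\bar k},\Lambda)\to R\Gamma(Y_{\bar k},\Lambda)$ in the derived category of Galois modules. If $c$ is homologically trivial, the cohomology of the fibre of this morphism in degree $d+1$ is an extension of $H^{d+1}(Z)$ by $H^d(Y)$. Its class
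\[\kappa(c)\in \Ext^1_k(H^{d+1}(Z),H^d(Y))\]
is, up to sign, a K\"unneth component of the Abel--Jacobi class of $c$ (see \cite[\S 9]{jannsen}, and compare \cite[\S 9.3]{kahn} for a curve on a surface). Composing $c$ with a correspondence on either side amounts to pulling back or pushing out $\kappa(c)$.

Suppose that a finite group $\Gamma$ acts on $Y$ and $Z$, that $f:Y\to Z$ is equivariant, and that $e\in\Lambda[\Gamma]$ is an idempotent such that $c=e\circ f^*$ is homologically trivial. Then the restriction of $\kappa(c)$ to $eH^{d+1}(Z)$ is the class of the relative cohomology sequence
\begin{equation}\label{eq2.1}
0\to eH^d(Y)\to eH^{d+1}(Z,Y)\to eH^{d+1}(Z)\to 0.
\end{equation}

\subsection{Hyodo--Kato cohomology (review)}
By a \emph{pair} $(U,U')$ we mean a morphism $U'\to U$ of smooth quasi-compact dagger varieties over $L$; $U'$ may be empty. The cohomology of a pair is that of the fibre of the pull-back map. We write $H^i(U,U')$ for geometric pro-\'etale cohomology.

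\begin{thm}[Colmez--Nizio\l]\label{t2.1}
To a pair one can attach finite-dimensional Hyodo--Kato cohomology groups $H^i_\HK(U,U')$ over $L$, with an action of $I$, and $I$-equivariant maps
\begin{align*}
\rho&:H^i(U,U')\to H^i_\HK(U,U')\otimes_L B_\st,\\
\iota&:H^i_\HK(U,U')\otimes_L B_\dR\iso H^i_\dR(U,U')\otimes_L B_\dR.
\end{align*}
These are natural in the pair and compatible with the long exact sequences. If $U$ and $U'$ are proper, the $B_\st$-linear extension of $\rho$ is bijective, and $\iota\circ\rho$ identifies $D_\dR(H^i(U,U'))$ with $H^i_\dR(U,U')$ as filtered spaces.
\end{thm}

For $U'=\emptyset$, the map $\rho$ is obtained from the basic comparison theorem \cite[Th. 1.3]{cn1} for a large Tate twist, by projecting syntomic cohomology to its Hyodo--Kato term. The isomorphism $\iota$ is constructed in \cite{cn1}, and the proper case is in \cite{cn2}. Finite dimensionality follows from \cite{gk}. The constructions of \cite{cn1} are natural transformations of complexes in the derived $\infty$-category, so the statement for pairs follows by taking fibres.

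\subsection{A local condition of nonvanishing}
Let $Y$ be as above, over $L$, with an action of a finite group $\Gamma$, and let $e\in\Lambda[\Gamma]$ be an idempotent. Let $T\subseteq Y^\an$ be an open subset which is the union of a sequence of $\Gamma$-stable affinoids $T_j$, each relatively compact in the next.

\begin{hyp}\label{h2}\
\begin{enumerate}
\item[(i)] $eH^i(Y)=0$ for $i\ne d$, and $D_\st(eH^d(Y))=0$.
\item[(ii)] The restriction $eH^d_\dR(Y)\to eH^d_\dR(T)$ is bijective.
\end{enumerate}
\end{hyp}

\begin{prop}\label{p2.3}
Assume Hypothesis \ref{h2}. Let $f:Y\to Z$ be a morphism to a smooth projective variety with good reduction. Let $B\subseteq Z^\an$ be a finite disjoint union of open polydiscs containing $f(T)$.\\
a) The correspondence $e\circ f^*$ is homologically trivial.\\
b) Let $M\subseteq H^{d+1}(Z)$ be a subrepresentation. Let $\Omega$ be a regular $(d+1)$-form on $Z$ whose class lies in $D_\dR(M)$, and let $\beta$ be a primitive of $\Omega$ on $B$. If $e[f^*\beta]\ne 0$ in $H^d_\dR(T)$, then the restriction of $\kappa(e\circ f^*)$ to $M$ is nonzero.
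\end{prop}

\begin{proof}
a) The image of $H^*(Z)$ in $eH^*(Y)$ is crystalline, hence zero by (i).

b) We first make $f$ equivariant. Let $\tilde Z=Z^\Gamma$ and $\tilde B=B^\Gamma$ be the products of copies of $Z$ and $B$ indexed by $\Gamma$, and put $\tilde f(y)=(f(gy))_{g\in\Gamma}$. This map is equivariant when $\Gamma$ permutes the factors, and $f=\pr\circ\tilde f$, where $\pr$ is the projection of index $1$. By a) applied to $\tilde f$, we have the sequence \eqref{eq2.1} for $\tilde Z$. Its pull-back by $e\circ\pr^*$ has class $\kappa(e\circ f^*)$.

Suppose that this class vanishes on $M$. Then $e\circ\pr^*$ lifts to an $I$-equivariant map
\[u:M\to eH^{d+1}(\tilde Z,Y).\]
The element $x=D_\dR(u)[\Omega]$ lies in $\Fil^{d+1}$ and lifts $[e\,\pr^*\Omega]$. Since $\Fil^{d+1}H^d_\dR(Y)=0$, there is only one such lift, namely the class of the relative cocycle $(e\,\pr^*\Omega,0)$.

Polydiscs have no de Rham cohomology in positive degrees. Using (ii), we may therefore define
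\[r:eH^{d+1}_\dR(\tilde Z,Y)\to eH^{d+1}_\dR(\tilde B,T)\simeq eH^d_\dR(T)\simeq eH^d_\dR(Y).\]
On $\tilde B$ we have $e\,\pr^*\Omega=d(e\,\pr^*\beta)$, hence
\begin{equation}\label{eq2.2}
r(x)_{|T}=\pm\, e[f^*\beta].
\end{equation}

We claim that $r$ is induced by an $I$-equivariant map $r_\HK$ between the Hyodo--Kato groups. The group $H^d_\dR(T)$ is the inverse limit of the finite-dimensional groups $H^d_\dR(T_j^\dagger)$. We may thus choose $j$ such that $eH^d_\dR(Y)$ injects into $eH^d_\dR(T_j^\dagger)$. Choose a finite disjoint union of closed polydiscs $B'\subset B$ containing $f(T_{j+1})$, and put $\tilde B'=(B')^\Gamma$. Theorem \ref{t2.1} applies to the pair $(\tilde B'^\dagger,T_j^\dagger)$. By means of $\iota$, we see that $\tilde B'^\dagger$ has no Hyodo--Kato cohomology in positive degrees. In both theories we get a map
\[eH^{d+1}_?(\tilde Z,Y)\to eH_?^{d+1}(\tilde B'^\dagger,T_j^\dagger)\simeq eH^d_?(T_j^\dagger),\qquad ?=\dR,\HK.\]
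For $?=\dR$, it is $r$ followed by the injection $eH^d_\dR(Y)\inj eH^d_\dR(T_j^\dagger)$. Injectivity of a linear map and inclusion of images can be tested after tensoring with $B_\dR$. So the map for $?=\HK$ factors uniquely through $eH^d_\HK(Y)$, which proves the claim.

Now consider the $B_\st$-linear and $I$-equivariant composition
\begin{multline*}
M\otimes B_\st\by{\rho\circ u} eH^{d+1}_\HK(\tilde Z,Y)\otimes B_\st\\
\by{r_\HK} eH^d_\HK(Y)\otimes B_\st\simeq eH^d(Y)\otimes B_\st.
\end{multline*}
Its source is spanned by $I$-invariants, because $M$ is crystalline. Its target has no nonzero invariants, by (i). It is therefore zero. After extending scalars to $B_\dR$ we find $r(x)=0$, and $e[f^*\beta]=0$ by \eqref{eq2.2}.
\end{proof}

\section{Some representation theory}\label{s3}

\subsection{Cuspidal representations of $K_v$}

\begin{defn}
An irreducible smooth representation $\lambda$ of $K_v$ is \emph{cuspidal} if, for the unipotent radical $N$ of every proper parabolic subgroup of $G_v$, it has no nonzero vector fixed by $N\cap K_v$. We write $e_\lambda$ for the central idempotent attached to $\lambda$.
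\end{defn}

This class of representations is stable under duality and under automorphisms of $\Lambda$.

\begin{lemma}\label{l3.2}
a) (cf. \cite{boyer}) Let $P\subset G_v$ be a proper parabolic subgroup and $U$ an admissible smooth representation of $P$. Then no cuspidal $\lambda$ occurs in $\Ind_P^{G_v}U$.\\
b) An irreducible supercuspidal representation $\sigma$ of $G_v$ contains a cuspidal $\lambda$ with the following property: every irreducible representation of $G_v$ containing $\lambda$ is an unramified twist of $\sigma$.
\end{lemma}

\begin{proof}
a) We may assume $P$ standard; let $N$ be its unipotent radical. Let $J=P\cap K_v(m)$, with $m\ge 1$. Choose $z$ in the centre of the Levi factor such that the groups $z^{-k}Jz^k$ increase with $k$ and their union contains $N$. The space of invariants of $z^{-k}Jz^k$ in $U$ is contained in $U^J$ and has the same finite dimension, so the two are equal. Hence $N$ acts trivially on $U$. As $G_v=PK_v$, we get
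\[\Hom_{K_v}(\lambda,\Ind_P^{G_v}U)=\Hom_{P\cap K_v}(\lambda,U)=0.\]

b) By \cite[(6.2.3), (8.4.1)]{bk}, there is an irreducible representation $\tau$ of a compact open subgroup of $G_v$ such that the irreducible representations containing $\tau$ are exactly the unramified twists of $\sigma$. After conjugation, this subgroup lies in $K_v$. Take for $\lambda$ an irreducible $K_v$-subrepresentation of $\sigma$ containing $\tau$. It has the stated property.

Suppose that $\lambda$ has nonzero vectors fixed by $N\cap K_v$, for the unipotent radical $N$ of a proper standard parabolic $P$. Then $\Hom_{P\cap K_v}(\lambda,U)\ne 0$ for some irreducible representation $U$ of the Levi quotient. So $\lambda$ occurs in an irreducible subquotient of $\Ind_P^{G_v}U$. Such a subquotient is never supercuspidal, a contradiction.
\end{proof}

\begin{lemma}\label{l3.3}
Under the hypotheses of Theorem \ref{T1}, $\pi_{1,v}\otimes\theta_v$ contains an unramified twist of $\sigma$.
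\end{lemma}

\begin{proof}
At a split place, the Weil representation $\theta_v$ is a degenerate principal series $\Ind_P^{G_v}\nu$, where $P$ is the parabolic subgroup of type $(n-1,1)$ and $\nu$ is a character \cite[App. D]{liu}; we use unnormalised induction. The group $P$ is the product of the centre of $G_v$ and the mirabolic subgroup $P'$.

Let $\tau$ be the representation of $P'$ compactly induced from a generic character of the upper unipotent subgroup. By \cite[\S 5]{bz}, $\sigma_{|P'}\simeq\tau$, and $\tau$ embeds into the restriction to $P'$ of any generic irreducible representation. Moreover $\tau\otimes\nu\simeq \tau$. So $\sigma$ embeds into $\pi_{1,v}\otimes\nu$ as a representation of $P'$.

The centre acts on both sides by unramified characters. After an unramified twist of $\sigma$ these characters agree, and the embedding is $P$-equivariant. Frobenius reciprocity now embeds $\sigma$ into $\Ind_P^{G_v}(\pi_{1,v}\otimes\nu)=\pi_{1,v}\otimes\theta_v$.
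\end{proof}

\subsection{Products of holomorphic forms}
From now on we keep the hypotheses of Theorem \ref{T1}, choose $\lambda\subset\sigma$ as in Lemma \ref{l3.2} b), and put $e=e_\lambda$. We identify $\theta$ with a space of holomorphic $1$-forms on $X_\infty$ by $\phi\mapsto\phi^*\alpha_\mu$.

\begin{prop}\label{p3.4}
There exist $\omega\in\pi_1^{K_p}$, $\alpha\in\theta^{K_p}$ and $g_1,g_2\in G_v$ such that
\[e(g_1\omega\otimes g_2\alpha)\ne 0\quad\text{in } H^0(X_{\infty,\C},\Omega^d\otimes\Omega^1).\]
\end{prop}

\begin{proof}
By Lemma \ref{l3.3}, there is a nonzero vector $\Sigma\in\pi_1\otimes\theta$ such that $e\Sigma=\Sigma$ for the diagonal action of $K_v$. We may take it fixed, in each of the two variables, by the factors of $K_p$ other than $K_v$. View $\Sigma$ as a nonzero section of $\Omega^d\boxtimes\Omega^1$ on $X_{K'}\times X_{K'}$, for some level $K'=K'_pK'^p$.

Write the complex points of $X_{K'}$ as classes $[z,h]$, with $z$ in the ball and $h\in G(\A_f)$. Let $([z_1,h_1],[z_2,h_2])$ be a point where $\Sigma$ does not vanish. The group $G$ is a rational variety by the Cayley transform, so $G(\Q)$ is dense in $G(\R)\times G(\Q_p)$. Choose $\delta\in G(\Q)$ such that $\delta h_{1,p}\in h_{2,p}K'_p$, and such that $\delta z_1$ is so close to $z_2$ that $\Sigma$ does not vanish at $([z_1,h_1],[\delta z_1,h_2])$. We have
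\[[\delta z_1,h_2]=[z_1,\delta^{-1}h_2]=[z_1,h_1g]\]
for some $g\in G(\A_f^p)$. Hence the restriction of $(1,g)\Sigma$ to the diagonal is nonzero. It is fixed by $e$, because $g$ commutes with $K_v$.

Since $\pi_{1,v}$ and $\theta_v$ are generated by their spherical vectors, $(1,g)\Sigma$ is a finite sum of tensors $g_1\omega\otimes g_2\alpha$ as in the statement. One of them has the required property.
\end{proof}

\section{The supersingular locus}\label{s4}

\subsection{Integral models (review)}\label{s4.1}
Let $K=K_pK^p$ be neat. Put $X=X_{K,L}$, and let $Y_m$ be the variety obtained by replacing $K_v$ with $K_v(m)$. It is a Galois covering of $X$ with group $\Gamma=\GL_n(\Z/p^m)$.

The product of $X_K$ with a suitable zero-dimensional Shimura variety is of PEL type \cite[\S 3]{rsz}. Fixing an $L$-point of the second factor, we get the following facts from \cite[\S 4]{rsz} and \cite[Ch. III]{ht}.

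\begin{itemize}
\item $X$ has a smooth projective model $\sX$ over $\sO_L$. It carries a universal abelian scheme $\sA$, with an action of $\sO_E$, a prime-to-$p$ polarisation and a $K^p$-level structure.
\item $\sA[p^\infty]$ is the product of a $p$-divisible group $\sG$ of dimension $1$ and height $n$, of its dual, and of \'etale and multiplicative groups. The completion of $\sX$ at a closed point $y$ is the universal deformation space of $\sG_y$.
\item $Y_m$ is the generic fibre of the scheme $\sY_m$ of Drinfeld level $p^m$ structures on $\sG$. This scheme is regular, and finite flat over $\sX$.
\item The Hecke maps lift to quasi-isogenies of $\sA$.
\end{itemize}

Let $S$ be the special fibre of $\sX$. For $0\le h\le d$, let $S_h\subseteq S$ be the closed subset where the \'etale rank of $\sG$ is $\le h$. Then $S_d=S$, and $S_0$ is the finite set of \emph{supersingular} points. We write $T_{h,m}\subseteq Y_m^\an$ for the inverse image of the tube $\tube{S_h}$. The tube $\tube{S_0}$ is a finite disjoint union of open polydiscs, so $T_{0,m}$ has an exhaustion as in Hypothesis \ref{h2}.

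Let $\sH$ be the direct summand of $H^1_\dR(\sA/X)$ belonging to $\sG$, with its Gauss--Manin connection. It has rank $n$ and contains the Hodge line bundle $\omega_\sG$. Put $\sE=\End(\sH)$. The Kodaira--Spencer map gives an isomorphism
\begin{equation}\label{eq4.1}
\ks:\Omega^1_X\iso \Hom(\sH/\omega_\sG,\omega_\sG)\subset\sE.
\end{equation}
By means of the polarisation, $\sE=\sH\otimes\sH^\vee$ is a direct summand of $H^2_\dR(\sA/X)$, and the image of $\ks$ consists of relative holomorphic $2$-forms. We keep the same notation for the pull-backs to $Y_m$.

\subsection{Localisation}

\begin{thm}\label{t4.1}
Let $\lambda'$ be a cuspidal representation of $K_v$ which factors through $\Gamma$, and let $\sF=\sO$ or $\sE$. For all $i$, restriction induces an isomorphism
\[e_{\lambda'}H^i_\dR(Y_m,\sF)\iso e_{\lambda'}H^i_\dR(T_{0,m},\sF).\]
\end{thm}

\begin{proof}
We use Berkovich spaces, in which the $T_{h,m}$ are open.

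The complement of a quasi-compact open subset in a smooth quasi-compact dagger space has finite-dimensional de Rham cohomology \cite[Th. 3.6]{gk}. This applies to the restriction of $\sA$ to $T_{h,m}$. The Leray spectral sequence of an abelian scheme degenerates, as one sees from the action of multiplication by integers. Hence the groups $H^i_\dR(T_{h,m},\sF)$ are finite-dimensional.

The \'etale rank is an isogeny invariant, so $G_v$ acts on the tower $(T_{h,m})_m$. Fix $h\ge 1$, and let $C_m=T_{h,m}-T_{h-1,m}$, a closed subset of $T_{h,m}$. Consider cohomology with supports:
\[Q^i=\varinjlim_m H^i_{\dR,C_m}(T_{h,m},\sF).\]
This is a smooth representation of $G_v$, whose $K_v(m)$-invariants are the term of index $m$. By the long exact sequence of cohomology with supports, it is admissible. By the same sequence and descending induction on $h$, it suffices to show that $e_{\lambda'}Q^i=0$.

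At a geometric point of $\sY_m$ above $S_h-S_{h-1}$, the kernel of the level structure is a direct summand of rank $n-h$ of $(\Z/p^m)^n$. It is locally constant on this stratum. Taking inverse images under the specialisation map, we get a partition of $C_m$ into open and closed subsets indexed by these direct summands.

In the limit, the index is the rational Tate module of the connected part of $\sG$, viewed as a point of the Grassmannian $P\backslash G_v$ of subspaces of dimension $n-h$ in $\Q_p^n$. Its formation commutes with isogenies. So $Q^i$ is a $G_v$-equivariant unital module over the ring of locally constant functions on $P\backslash G_v$. By \cite[1.14, 2.23]{bz}, $Q^i\simeq\Ind_P^{G_v}U$ for a smooth representation $U$ of $P$.

Evaluation at $1$ maps $(Q^i)^{K_v(m)}$ onto $U^{P\cap K_v(m)}$, so $U$ is admissible. Since $1\le n-h\le n-1$, the parabolic subgroup $P$ is proper, and Lemma \ref{l3.2} a) applies.
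\end{proof}

Let $e_0\in\Lambda[\Gamma]$ be the sum of the $e_{\lambda'}$, for all cuspidal $\lambda'$ factoring through $\Gamma$. It has rational coefficients and is fixed by $g\mapsto g^{-1}$.

\begin{cor}\label{c4.2}
For $i\ne d$, $e_0$ kills the de Rham cohomology of $Y_m$ in degree $i$, and also its $l$-adic cohomology for every prime $l$.
\end{cor}

\begin{proof}
The space $T_{0,m}$ is Stein of dimension $d$, so Theorem \ref{t4.1} gives the de Rham statement for $i>d$. Poincar\'e duality gives it for $i<d$. As $Y_m$ and the action of $\Gamma$ are defined over $E$, the rest follows by comparison with Betti cohomology.
\end{proof}

\subsection{Ramification}

\begin{prop}\label{p4.3}
We have $D_\st(e_0H^d(Y_m))=0$.
\end{prop}

\begin{proof}
We begin with a prime $l\ne p$. Let $\sY_s$ be the special fibre of $\sY_m$, and let $q:\sY_s\to S$ be the projection. A geometric point of $\sY_s$ above $y$ is a surjection of $(\Z/p^m)^n$ onto the group of points of $\sG_y[p^m]$. Its kernel is a nonzero direct summand. Choose a line in this kernel. The surjection is fixed by the unipotent radical of the stabiliser of that line in $\Gamma$. Therefore $e_0$ kills the stalks of $q_*\Q_l$, and
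\[e_0H^*(\sY_m,\Q_l)=e_0H^*(\sY_s,\Q_l)=0.\]

Since $\sY_m$ is regular and proper over $\sO_L$, absolute purity \cite[Exp. XVI, XVII]{ilo} makes $H^i_{\sY_s}(\sY_m,\Q_l(d+1))$ dual to $H^{2d+2-i}(\sY_s,\Q_l)$. So $e_0$ kills these groups too. By the localisation sequence, it kills the \'etale cohomology of the scheme $Y_m$ over $L$. The group $I$ has $l$-cohomological dimension $1$, hence
\[\bigl(e_0H^d(Y_{m,\bar L},\Q_l)\bigr)^I=0.\]
By the monodromy theorem, it follows that the trivial representation of $I$ is not a Jordan--H\"older constituent of $e_0H^d(Y_{m,\bar L},\Q_l)$.

We now pass to $l=p$. Ochiai \cite{ochiai} proves that, for a smooth proper variety $Y'$ over $\Q_p$ and $g\in I$,
\[\sum_i(-1)^i\Tr\bigl(g\mid H^i(Y'_{\bar L},\Q_l)\bigr)=\sum_i(-1)^i\Tr\bigl(g\mid D_\pst H^i(Y'_{\bar L},\Q_p)\bigr).\]
Apply this to the quotients $Y_m/\Gamma'$, for the subgroups $\Gamma'\subseteq\Gamma$; they are smooth, proper and defined over $\Q_p$. The character of $e_0\Q[\Gamma]$ is rational. By Artin's induction theorem, it is a $\Q$-linear combination of the characters of the $\Q[\Gamma/\Gamma']$. The equality of traces therefore holds for the parts of the cohomology of $Y_m$ cut out by $e_0$.

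By Corollary \ref{c4.2}, only degree $d$ contributes. Hence the trivial representation of $I$ does not occur in $D_\pst(e_0H^d(Y_m))$. The space of $I$-invariants of this module is $D_\st(e_0H^d(Y_m))$.
\end{proof}

Thus Hypothesis \ref{h2} holds for $(Y_m,T_{0,m},e)$, for every $K^p$ and every $m$ such that $\lambda$ factors through $\Gamma$.

\section{Variation along a Hecke orbit}\label{s5}

\subsection{The action of the division algebra}\label{s5.1}
Write $Y=Y_m$. Let $y\in S_0$, and let $W\subset Y^\an$ be the inverse image of $\tube{y}$: it is a Lubin--Tate space of level $m$. The ring $\End(\sG_y)$ is the maximal order $\sO_D$ of a division algebra $D$ of dimension $n^2$ over $\Q_p$. The group $\sO_D^\times$ acts on $W$ and commutes with $\Gamma$.

On $W$, the bundle $\sH$ is generated by an $n$-dimensional space $H_y$ of horizontal sections, the isocrystal of $\sG_y$. The image of $D$ spans $\End_L(H_y)$. In particular,
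\begin{equation}\label{eq5.1}
H^d_\dR(W,\sE)=H^d_\dR(W)\otimes_L\End_L(H_y).
\end{equation}

\begin{lemma}\label{l5.1}
Let $h\in\sO(W)$. The map $\gamma\mapsto\gamma^*h$ from $\sO_D^\times$ to the Fr\'echet space $\sO(W)$ is continuous. For $\xi\in D$, and $t$ tending to $0$ in $\Q_p$,
\[\lim_{t\to 0}\frac{\exp(t\xi)^*h-h}{t}=\pm\Tr\bigl(\xi\cdot\ks(dh)\bigr).\]
\end{lemma}

\begin{proof}
The action of $\sO_D^\times$ on the functions of each affinoid in the standard exhaustion of $W$ is locally analytic \cite{sheth}. So the map is continuous, and the limit is $\partial_\xi h$ for a vector field $\partial_\xi$ on $W$.

The period map $W\to\P(H_y)$, which sends a point to its Hodge line, is \'etale and $\sO_D^\times$-equivariant \cite{gh}. Hence $\partial_\xi$ is the pull-back of the vector field defined by $\xi$ on $\P(H_y)$. At a line $\ell\subset H_y$, the latter is the composition $\ell\by{\xi}H_y\to H_y/\ell$, up to a sign depending on conventions. The cotangent space at $\ell$ is $\Hom(H_y/\ell,\ell)$, paired with the tangent space by the trace. Its identification with $\Omega^1_W$ by the period map is \eqref{eq4.1}, whence the formula.
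\end{proof}

For $g\in G(\A_f^p)$, let $Y^g$ be the variety obtained from $Y$ by replacing $K^p$ with $K^p\cap gK^pg^{-1}$. It has two $\Gamma$-equivariant Hecke maps $q,q_g:Y^g\to Y$, given by the elements $1$ and $g$.

\begin{lemma}\label{l5.2}
There is a dense subgroup $\mathcal{J}\subset\sO_D^\times$ with the following property. For every $\gamma\in\mathcal{J}$, there exist $g\in G(\A_f^p)$ and a $\Gamma$-equivariant open immersion $j:W\inj (Y^g)^\an$ such that $q\circ j$ is the inclusion of $W$ in $Y^\an$, and $q_g\circ j$ is $\gamma$ followed by this inclusion.
\end{lemma}

\begin{proof}
Let $J$ be the $\Q$-group of $E$-linear self-quasi-isogenies of $\sA_y$ preserving the polarisation. The point $y$ is basic, so $J(\Q_p)$ is the analogous group for $\sA_y[p^\infty]$ \cite[Th. 6.30]{rz}. In particular, $D^\times$ is a direct factor of $J(\Q_p)$. Being a unitary group, $J$ is a rational variety and $J(\Q)$ is dense in $J(\Q_p)$. Hence the elements of $J(\Q)$ which induce automorphisms of $\sA_y[p^\infty]$ have a dense image $\mathcal{J}$ in $\sO_D^\times$.

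Choose a full prime-to-$p$ level structure $\eta$ on $\sA_y$ refining the given one. By the Serre--Tate theorem, $W$ classifies the deformations of $\sA_y$ with its endomorphisms and polarisation, together with a level $p^m$ structure on $\sG$. The structure $\eta$ extends uniquely to each deformation. This lifts the inclusion of $W$ to all prime-to-$p$ levels, and defines $j$.

An element $\gamma$ as above acts on $W$ by changing the identification of the special fibre with $\sA_y$. Up to prime-to-$p$ isogeny, this leaves the deformed abelian variety and its level structure at $p$ unchanged. It replaces $\eta$ by its translate under an element $g\in G(\A_f^p)$, given by the action of $\gamma^{\pm1}$ on the prime-to-$p$ Tate module. This $g$ has the required property.
\end{proof}

\subsection{Nonvanishing of a local class}\label{s5.2}
Take $\omega,\alpha,g_1,g_2$ as in Proposition \ref{p3.4}. Choose $K^p$ so small that $\omega$ and $\alpha$ are forms on $X$. Choose $m$ so large that $\lambda$ factors through $\Gamma$ and that $g_1,g_2$ define Hecke maps $f_1,f_2:Y\to X$. Thus
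\begin{equation}\label{eq5.2}
e(f_1^*\omega\otimes f_2^*\alpha)\ne 0.
\end{equation}

Let $h_0$ be a primitive of $\alpha$ on $\tube{S_0}$. On $Z=X\times X$ and on its open subset $B=\tube{S_0}\times\tube{S_0}$, put
\[\Omega=\pr_2^*\alpha\wedge\pr_1^*\omega,\qquad \beta=\pr_2^*h_0\cdot\pr_1^*\omega,\]
so that $d\beta=\Omega_{|B}$. For $g\in G(\A_f^p)$, let
\[f^g=(f_1\circ q,\ f_2\circ q_g):Y^g\to Z.\]
It maps the supersingular tube $T^g\subset (Y^g)^\an$ into $B$.

\begin{thm}\label{t5.3}
There exists $g\in G(\A_f^p)$ such that $e[(f^g)^*\beta]\ne 0$ in $H^d_\dR(T^g)$.
\end{thm}

\begin{proof}
Consider the form
\[s=f_1^*\omega\otimes\ks(f_2^*\alpha)\in H^0(Y,\Omega^d\otimes\sE).\]
By \eqref{eq5.2}, $es\ne 0$. Now $es$ is a form of top degree on $Y$ with values in relative holomorphic $2$-forms, so it is a regular $(d+2)$-form on the smooth projective variety $\sA\times_XY$. By Hodge theory, its class in $H^{d+2}_\dR(\sA\times_XY)$ is nonzero. This class is the image of $e[s]\in H^d_\dR(Y,\sE)$ under the Leray decomposition. Hence $e[s]\neq 0$.

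By Theorem \ref{t4.1}, there is a point $y\in S_0$ such that $e[s]$ remains nonzero on the corresponding space $W$. Put $h=f_2^*h_0\in\sO(W)$, so that $dh=f_2^*\alpha$. By \eqref{eq5.1}, and since $D$ spans $\End_L(H_y)$, there is $\xi\in D$ such that
\begin{equation}\label{eq5.3}
e\bigl[\Tr(\xi\cdot\ks(dh))\,f_1^*\omega\bigr]\ne 0\quad\text{in } H^d_\dR(W).
\end{equation}

The differential $\Omega^{d-1}(W)\to\Omega^d(W)$ is a continuous map of Fr\'echet spaces whose cokernel $H^d_\dR(W)$ is finite-dimensional. Its image is therefore closed. So the linear map
\[\sO(W)\to H^d_\dR(W),\qquad h'\mapsto e[h'\,f_1^*\omega]\]
is continuous, with separated target. By Lemma \ref{l5.1}, the function
\[c:\sO_D^\times\to H^d_\dR(W),\qquad c(\gamma)=e[\gamma^*h\cdot f_1^*\omega]\]
is continuous, and its derivative at $1$ in the direction $\xi$ is the class \eqref{eq5.3}, up to sign. Thus $c$ is not identically zero, and $c(\gamma)\neq 0$ for some $\gamma$ in the dense subgroup $\mathcal{J}$.

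Let $g$ and $j$ be attached to $\gamma$ by Lemma \ref{l5.2}. Then $j(W)\subseteq T^g$, and
\[j^*(f^g)^*\beta=\gamma^*h\cdot f_1^*\omega.\]
Since $j$ is $\Gamma$-equivariant, $j^*e[(f^g)^*\beta]=c(\gamma)\ne 0$.
\end{proof}

\section{Proofs of Theorem \ref{T1} and of its corollaries}\label{s6}

\subsection{Proof of Theorem \ref{T1}}
We keep the notation of \S \ref{s5.2}, take $g$ as in Theorem \ref{t5.3}, and write $f^g=(a_1,a_2)$. The varieties $X$, $Y^g$ and the Hecke maps $a_1,a_2$ are defined over $E$. Let $K'$ be the level of $Y^g$.

Write $\alpha=\phi_0^*\alpha_\mu$ with $\phi_0\in\theta^K$. Let $t$ be a Hecke operator of level $K$ which acts on $H^*(X)$ as the projector onto the $\pi_1$-isotypic component. Put
\[M=tH^d(X)\otimes\phi_0^*\ell_\mu\subseteq H^{d+1}(Z).\]
This is a Galois subrepresentation. By the functoriality of the comparison isomorphism, the class of $\Omega$ lies in $D_\dR(M)$.

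Hypothesis \ref{h2} holds for $(Y^g,T^g,e)$ by \S \ref{s4}, and $Z$ has good reduction. By Proposition \ref{p2.3} and Theorem \ref{t5.3}, the correspondence $e\circ(f^g)^*$ is homologically trivial, and its class is nonzero in $\Ext^1_L(M,eH^d(Y^g))$.

Decompose $H^d(Y^g)$ into isotypic components. There is a representation $\pi_2$ such that the projection of our class to the $\pi_2$-isotypic component is nonzero. Then $e\pi_2\ne 0$, so $\pi_{2,v}$ contains $\lambda$. By the choice of $\lambda$, it is an unramified twist of $\sigma$.

Let $t'$ be a Hecke operator of level $K'$ acting as the projector onto this component, and let $b:Y^g\to X$ be the natural projection. Put
\[t_1=a_1^*\circ t\circ b_*,\qquad t_2=t'\circ e,\qquad \phi=\phi_0\circ a_2\in\theta^{K'}.\]
These $t_1,t_2$ are Hecke operators of level $K'$ attached to $\pi_1,\pi_2$. Since $f^g=(a_1\times a_2)\circ\Delta$, we have an equality of correspondences
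\[\FJ(t_1,t_2;\phi)=t'\circ\bigl(e\circ(f^g)^*\bigr)\circ\bigl((t\circ b_*)\times(\phi_0^*\circ t_\mu)\bigr).\]
The middle factor is homologically trivial, hence so is the cycle. The right factor maps $H^d(Y^g)\otimes\ell_\mu$ onto $M$, and this surjection has a Galois-equivariant section given by a multiple of $b^*$. Therefore $\kappa(\FJ(t_1,t_2;\phi))$ is nonzero over $L$, and a fortiori over $E$.\qed

\subsection{Proof of Corollary \ref{C1}}
The class just found lies in $H^1$ of a direct sum of copies of the representation \eqref{eqR}, so one of its components is nonzero. The group $\PGL_n(\Q_p)$ has infinitely many supercuspidal representations and only finitely many characters. We may therefore apply Theorem \ref{T1} to infinitely many $\sigma$, no two of which are twists of each other.\qed

\subsection{Proof of Corollary \ref{C2}}
By Hypothesis \ref{h1}, $R(\pi_1)$ has all the Hodge types $(i,d-i)$, so $\pi_1$ occurs in $H^0(X_{\infty,\C},\Omega^d)$. It is generic at the split places, because its base change is cuspidal. Theorem \ref{T1} thus applies to all but finitely many primes $p$ which split completely in $E$.

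For each of them, take for $\sigma$ a simple supercuspidal representation with trivial central character. Its Langlands parameter has Swan conductor $1$. It is therefore not induced from a nontrivial unramified extension, and remains irreducible on the inertia group. The resulting $\pi_2$ has a supercuspidal component at a split place, so its base change is cuspidal. A given representation is supercuspidal at only finitely many places, so we obtain infinitely many $\pi_2$ as $p$ varies.

a) The functional $\FJ_\epsilon$ takes its values in the Chow group modulo the common kernel of the $l$-adic Abel--Jacobi maps \cite[\S 1.1]{liu}. It is nonzero by Theorem \ref{T1}.

b) The Abel--Jacobi class of a cycle lies in $H^1_g$ at the places above $p$ \cite[Th. B]{nn}. The Weil--Deligne representation of $R$ is pure of weight $-1$ at every finite place \cite{car1,car2}. Hence $H^1_g=H^1_f$ above $p$, and the local $H^1$ vanishes at the other finite places.

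c) We first show that every nonzero subrepresentation $R'\subseteq R$ has at least $n$ distinct Hodge--Tate weights at $v$. After extending scalars to an algebraically closed field, write
\[D_\pst(R)=D_1^\vee\otimes D_2,\]
where $D_1$ comes from $R(\pi_1)\otimes\ell_\mu$ and $D_2$ from $R(\pi_2)$. The group $I$ acts trivially on $D_1$, since $X$ has good reduction. It acts irreducibly on $D_2$, by local--global compatibility at $p$ \cite{car2} and the choice of $\sigma$. So $D_\pst(R')=D'\otimes D_2$ for a nonzero subspace $D'\subseteq D_1^\vee$. The Hodge filtration of $R'$ is the induced one, which is a tensor product filtration. As the filtration of $D_2$ has $n$ jumps, the claim follows.

Suppose now that the cycle is algebraically equivalent to $0$ over $\bar E$; we use the usual coniveau argument (cf. \cite[Prop. 9.1]{kahn}). Over a finite extension $E'$ of $E$, each component of its class in $H^1(E',R)$ comes from the Tate module of a Jacobian, through a map of Galois representations with values in $R$. Let $R'$ be the sum of the conjugates of the image of this map under $\operatorname{Gal}(\bar E/E)$. It is a subrepresentation with at most two distinct Hodge--Tate weights. If $n\ge 3$, it must be zero. Then the class vanishes over $E'$, hence over $E$, which contradicts Theorem \ref{T1}.\qed

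\end{document}
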